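# Outage Capacity of Stored Quantum Channel Calls and the Cost of Parallelization

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how many calls to an unknown quantum channel can be saved by using it adaptively, or in an indefinite causal order, rather than in parallel. The approach is to make all calls in advance, store them in a buffer, and spend them on demand under an outage constraint. First, for input dimension $d$, we show that $N$ stored calls serve $k$ adaptive requests exactly with probability $\binom Nk/\binom{N+d^2-1}{k}$, and that no device does better. The $\epsilon$-outage capacity is therefore $1-(1-\epsilon)^{1/(d^2-1)}$ requests per stored call. We then show that a reserve of $dk$ further calls gives the same probability for every $k$-call strategy, whatever its causal structure. Thus adaptivity and indefinite causal order together save at most a factor $O(d^2)$, for any task and any noise. Finally, we construct a decision problem on which adaptivity alone saves a factor $\Omega(d^2/\log^3 d)$.

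## I. Introduction

Channel discrimination, metrology and quantum query algorithms all gain information by calling an unknown channel. The calls can be made in parallel on an entangled input, or adaptively, with each input depending on earlier outputs. The formalism also admits strategies in which the calls have no definite order [2], [3]. At a fixed number of calls, each class is strictly stronger than the one before [4], [5]. The basic quantitative question is how many more calls a parallel strategy needs to catch up.

Answers are known for particular tasks. Adaptivity does not improve the Stein exponent of channel discrimination [6], although the finite-length parallelization in [7] uses quadratically many calls. For estimating a single parameter, neither adaptivity nor a superposition of orders gives an asymptotic gain [8]. For unitary channels, one can estimate the channel and then imitate it, at a cost linear in the number $k$ of calls [9]. For noisy channels, the same method costs order $k^2$.

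The general tool has been port-based teleportation [10], which was used in [11] to replace each adaptive call by a separate block of parallel calls. At fixed dimension and fixed total error, this costs order $k^2$ calls with the exact heralded protocol [12], and order $k^{3/2}$ with the best approximate one [13]. Reusing one block was proposed in [14] and analyzed there in terms of the fidelity of the remaining resource. Two consecutive uses are studied in [15]. The optimal probability of retrieving one call from $N$ stored unitary calls was found in [16]. The optimal port-based scheme for $k$ inputs *presented together* was found in [17]. To our knowledge, no general simulation with cost linear in $k$ was known for noisy channels, even for adaptive strategies.

We obtain one by using an idea from physical layer security. Gungor, Tan, Koksal, El-Gamal and Shroff [1] separate the time at which secrecy is generated from the time at which it is needed. Key bits go into **one buffer shared by all messages**, each message draws on it at its deadline, and occasional **outages** are declared. Here the stored resource is the channel call itself. We show that a suitable quantum buffer behaves exactly like such a queue: serving a request removes one call and leaves a perfect buffer of the next smaller size.

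The buffer state is that of optimal probabilistic port-based teleportation [12], and our success probability is the number obtained in [17] for simultaneous inputs. Four things are new:

- the probability is attained for any number of adaptive requests;
- it is optimal among all devices;
- it extends to indefinite causal order;
- the resulting factor $d^2$ is necessary, up to logarithms, even for decision problems.

Section II gives the model, and Section III the capacity results. Section IV determines the cost of parallelization. Section V sizes the buffer, Section VI gives numerical values, and Section VII concludes. The longer proofs appear in the Appendices.

## II. System Model

The unknown channel $\mathcal E$ has input dimension $d\ge2$ and a finite-dimensional output $B$. For a $d\times d$ matrix $U$, write $|U\rangle\rangle=\sum_i|i\rangle_A\otimes U|i\rangle_R$. The Choi operator of the channel is
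$$J=(\mathrm{id}_A\otimes\mathcal E_{R\to B})(|1\rangle\rangle\langle\langle1|),\qquad \mathrm{Tr}_BJ=1_A .$$

A *device* works in two phases.

1. **Storage.** It makes $N$ calls to $\mathcal E$, possibly adaptively, and keeps a quantum memory. It then loses access to $\mathcal E$.
2. **Service.** A user submits $k$ input systems, one at a time. Each must be answered before the next arrives. The user may keep a quantum memory and process it between requests. At any request, the device may declare an outage.

The device must be *exact*. That is, for every user, the unnormalized final state on the event of no outage equals $p(\mathcal E)$ times the state produced by $k$ true calls. The outage probability of the device is $\sup_{\mathcal E}(1-p(\mathcal E))$.

**Definition 1.** A rate $r$ is $\epsilon$-achievable if, for all large $N$, some device serves $\lfloor rN\rfloor$ requests with outage probability at most $\epsilon$. The $\epsilon$-outage capacity $C^\epsilon$ is the supremum of such rates.

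**Definition 2.** A *general $k$-call strategy* with input $I$ and output $O$ is a completely positive map $\mathcal T$ from $(AB)^{\otimes k}\otimes I$ to $O$ such that $\xi\mapsto\mathcal T(J^{\otimes k}\otimes\xi)$ is trace preserving for every channel $\mathcal E$. A strategy is *adaptive* if it is a circuit with $k$ calls. It is *parallel* if all its calls are made at once.

**Remark 1.** Definition 2 includes all circuits, the quantum switch [3], and all process matrices [2], with $\mathcal E$ inserted in every slot. Several unknown channels can be treated by taking $\mathcal E$ to be their tensor product.

We use standard representation theory [18]. Partitions $\lambda$ of $n$ have at most $d$ rows, and $\lambda_d$ is the length of row $d$. The irreducible representation $U_\lambda$ of $\mathrm U(d)$ acts on a space $Q_\lambda$ of dimension $d_\lambda$. It occurs in $A^{\otimes n}$ with multiplicity $f_\lambda$, and $\Pi_\lambda$ is its isotypic projector. Pieri's rule says that $Q_\alpha\otimes A^{\otimes j}$ contains exactly those $Q_\lambda$ for which $\lambda$ is obtained from $\alpha$ by adding $j$ boxes. Integrals over unitaries use the Haar probability measure.

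Let $S_n$ project onto the symmetric subspace of $(AR)^{\otimes n}$, and put
$$\omega_n=\mathrm{Tr}_{R^n}S_n=\sum_{\lambda\vdash n}\frac{d_\lambda}{f_\lambda}\Pi_\lambda,\qquad D_n=\mathrm{Tr}\,\omega_n=\sum_{\lambda\vdash n}d_\lambda^2=\binom{n+d^2-1}{n}.\tag{1}$$
The operator $\omega_n$ is invertible and commutes with permutations.

## III. Capacity Results

Both results in this section involve the following quantity, defined for $1\le k\le N$:
$$P(N,k)=\frac{D_{N-k}}{D_N}=\frac{\binom Nk}{\binom{N+d^2-1}{k}}=\prod_{i=1}^{d^2-1}\Big(1-\frac{k}{N+i}\Big).\tag{2}$$
In particular,
$$P(N,k)\ \ge\ (1-k/N)^{d^2-1}\ \ge\ 1-(d^2-1)k/N.\tag{3}$$

### A. Adaptive Requests

**Theorem 1.** *There is an exact device that makes its $N$ calls in parallel and serves $k$ adaptive requests with $p(\mathcal E)=P(N,k)$ for every channel. If $\dim B\ge d$, no exact device has outage probability below $1-P(N,k)$. In that case, for $0<\epsilon<1$,*
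$$C^\epsilon=1-(1-\epsilon)^{1/(d^2-1)}.\tag{4}$$

Achievability is proved in Appendix A and the converse in Appendix B. The scheme is as follows. The buffer of size $n$ is the unit vector
$$|\Omega_n\rangle=D_n^{-1/2}\,\omega_n^{1/2}|1\rangle\rangle^{\otimes n}\in(AR)^{\otimes n}.$$
The device prepares $|\Omega_N\rangle$ and sends every port $R_i$ through the channel. When a request $A_0$ finds $n$ ports left, the device measures $A^{\otimes n}A_0$ with the Kraus operators
$$K_i=n^{-1/2}\big(\langle\langle1|_{A_iA_0}\otimes\omega_{n-1}^{1/2}\big)\,\omega_n^{-1/2},\qquad i=1,\dots,n.\tag{5}$$
Here $\omega_{n-1}$ acts on the systems $A_j$ with $j\ne0,i$. On outcome $i$, the device hands over the stored output $B_i$. The remaining outcome is an outage.

**Lemma 1.** *The operator $X_n=\sum_iK_i^\dagger K_i$ is a projector and commutes with every $\Pi_\lambda$. Moreover, $X_n\Pi_\lambda=\Pi_\lambda$ whenever $\lambda_d\ge1$.*

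The rows of $\lambda$ thus act as $d$ compartments of the buffer. An outage can occur only when the shortest compartment is empty.

**Example 1.** Let $d=2$, $N=3$ and $k=2$. Splitting the calls into separate buffers of sizes two and one succeeds with probability $\frac25\cdot\frac14=\frac1{10}$. One shared buffer succeeds with probability $\frac36\cdot\frac25=\frac15$.

### B. Arbitrary Causal Structure

A general strategy has no first call, so its calls cannot be served one after another. The same success probability can nevertheless be reached.

**Theorem 2.** *Let $\mathcal T$ be a general $k$-call strategy, and let $N\ge k$. There is a parallel strategy with $N+dk$ calls that implements $\mathcal T$ exactly with heralded probability $P(N,k)$, for every channel. The calls can be made before the input $I$ is supplied.*

The proof is in Appendix C. We place a reserve of $k$ calls in each of the $d$ compartments, so that no $k$ withdrawals can empty one. By Lemma 1, the withdrawals then act as a no-signalling channel, on which every general strategy is normalized. To keep the output exact, we declare an outage whenever the reserve has been touched. This plays the part of the artificial outage in [1].

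## IV. The Cost of Parallelization

A *decision problem* is a pair of disjoint sets of channels with the same input and output systems. Let $Q_{\rm par}\ge Q_{\rm ad}\ge Q_{\rm gen}$ be the least numbers of calls with which parallel, adaptive and general strategies decide it with error at most $1/3$.

**Theorem 3.** *Every decision problem with input dimension $d$ satisfies*
$$Q_{\rm par}\le55\,d^2\,Q_{\rm gen}.\tag{6}$$
*For every large $d$, there is a decision problem with*
$$Q_{\rm ad}=O(\log d),\qquad Q_{\rm par}=\Omega(d^2/\log^2d).\tag{7}$$

*Proof.* The majority vote of nine runs of an optimal general strategy is a general strategy with $k=9Q_{\rm gen}$ calls and error below $1/6$. Apply Theorem 2 with $N=6(d^2-1)k$. By (3), the outage probability is at most $1/6$. The total number of calls is $9(6d^2+d-6)Q_{\rm gen}\le55d^2Q_{\rm gen}$. The problem in (7) is constructed in Appendix D. ∎

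Hence the largest possible saving is $d^2$, up to logarithmic factors, whether or not indefinite causal order is allowed. Unstructured search, by comparison, gives a saving of order $\sqrt d$ [19].

The simulation does not depend on the task, so it also applies to estimation.

**Corollary 1.** *Let $\mathcal E_\theta$ be a smooth family of channels with any number of parameters. Suppose the outcome of a general $k$-call strategy has Fisher information matrix $F(\theta)$. Then a parallel strategy with $(d^2+d)k$ calls has Fisher information matrix at least $F(\theta)/e$ for all $\theta$.*

*Proof.* Take $N=d^2k$ in Theorem 2. The outage probability does not depend on $\theta$, so the Fisher matrix is multiplied by $P(N,k)$. By (3), this factor is at least $1/e$. ∎

In particular, no causal structure changes how the attainable Fisher information scales with the number of calls.

## V. Sizing the Buffer

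The capacity also determines the buffer size at finite $k$, up to an additive constant.

**Theorem 4.** *Let $\dim B\ge d$ and $0<\epsilon<1$. The least number $N_\epsilon(k)$ of stored calls that serves $k$ requests with outage probability at most $\epsilon$ satisfies*
$$\frac{k}{C^\epsilon}-(d^2-1)\le N_\epsilon(k)<\frac{k}{C^\epsilon}.$$

*Proof.* By (2),
$$1-\frac{k}{N+1}\le P(N,k)^{1/(d^2-1)}\le1-\frac{k}{N+d^2-1}.$$
By Theorem 1, $N$ calls suffice exactly when the middle term is at least $1-C^\epsilon$. The right inequality gives the lower bound. The left inequality shows that $N=\lceil k/C^\epsilon\rceil-1$ suffices. ∎

For small $\epsilon$, the buffer needs about $(d^2-1)k/\epsilon$ calls. The reserve in Theorem 2 adds only a fraction of order $\epsilon/d$ to this.

## VI. Numerical Results

The table evaluates (2) for qubit inputs and $\epsilon=0.1$, where $C^\epsilon\approx0.0345$. Each entry is a number of parallel calls. The first row gives every request its own optimal buffer, all of equal size.

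| | $k=1$ | $k=10$ | $k=100$ | $k=1000$ |
|---|---|---|---|---|
| Separate buffers | 27 | 2,840 | 284,600 | 28,473,000 |
| Shared buffer (Theorem 1) | 27 | 288 | 2,896 | 28,975 |
| General strategy (Theorem 2) | 29 | 308 | 3,096 | 30,975 |

## VII. Conclusions

Calls to an unknown quantum channel can be stored and spent later at a constant rate, and (4) is the optimal rate at outage probability $\epsilon$. As a result, adaptive and causally indefinite strategies can be made parallel at a cost linear in their length. The factor $d^2$ is optimal for storage at every $k$, and optimal up to $O(\log^3d)$ for decision problems. We have not removed this logarithmic gap. We also do not know whether the reserve of $dk$ calls in Theorem 2 is necessary.

## Appendix A: Proof of Lemma 1 and Achievability in Theorem 1

*Proof of Lemma 1.* Put $|U,n\rangle=\omega_n^{1/2}|U\rangle\rangle^{\otimes n}$. In the Schur basis, $|U\rangle\rangle^{\otimes n}$ is the direct sum over $\lambda$ of $|U_\lambda\rangle\rangle$ tensored with a fixed vector of squared norm $f_\lambda$. Schur orthogonality and (1) give
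$$\int|U,n\rangle\langle U,n|\,dU=S_n.\tag{8}$$
Thus $v\mapsto\langle U,n|v\rangle$ identifies the symmetric subspace isometrically with the homogeneous polynomials of degree $n$ in the entries of $\bar U$, viewed in $L^2(\mathrm U(d))$. The block $\lambda$ corresponds to the span of the entries of $\bar U_\lambda$.

Let $K=\sqrt n\,K_1$ and $S=S_n\otimes1_{A_0}$. From (5),
$$K\big(|U,n\rangle\otimes\xi\big)=(U\xi)_{R_1}\otimes|U,n-1\rangle.\tag{9}$$
Together with (8), this gives $KSK^\dagger=1_{R_1}\otimes S_{n-1}$. Hence $KS$ is a partial isometry, and $SK^\dagger KS$ is the projector onto the range of $SK^\dagger$.

The operator $X_n$ is the average of $K^\dagger K$ over permutations of the ports. It therefore commutes with $S$ and with each $\Pi_\lambda$, and $SK^\dagger KS=X_nS$.

By (9), the range of $SK^\dagger$ consists of the functions $U^\dagger G(U)$, where $G$ is a $\mathbb C^d$-valued homogeneous polynomial of degree $n-1$ in $\bar U$. Let $F$ be a $\mathbb C^d$-valued function in a block with $\lambda_d\ge1$. Then $F=\overline{\det U}\,F_0$, with $F_0$ a polynomial of degree $n-d$ in $\bar U$. Since $\overline{\det U}\,U=(\operatorname{adj}U)^\dagger$ has degree $d-1$ in $\bar U$, the function $G=UF$ has degree $n-1$. So $F$ lies in the range.

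It follows that $YS=0$ for $Y=X_n^2-X_n$, and also for $Y=(1-X_n)\Pi_\lambda$ when $\lambda_d\ge1$. These operators act trivially on $R^n$. Tracing out $R^n$ gives $Y(\omega_n\otimes1)=0$, and hence $Y=0$. ∎

The lemma can also be read off from the spectrum of the port-based teleportation operator computed in [12].

*Achievability.* By Lemma 1, the operators $K_i$ and $1-X_n$ form a measurement. For every request $\xi$,
$$K_i\big(|\Omega_n\rangle\otimes\xi\big)=\sqrt{\frac{D_{n-1}}{nD_n}}\;\xi_{R_i}\otimes|\Omega_{n-1}\rangle.$$
By linearity, this also holds when the request is entangled with the user's memory. The channel acts only on the ports, so it commutes with $K_i$.

Thus, with total probability $D_{n-1}/D_n$, the returned system is exactly the channel output for the request. The other ports then hold exactly the stored buffer of size $n-1$, uncorrelated with the user. Induction gives
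$$p(\mathcal E)=\prod_{n=N-k+1}^{N}\frac{D_{n-1}}{D_n}=P(N,k).\qquad∎$$

## Appendix B: Proof of the Converse in Theorem 1

Restrict to unitary channels $U$ into a fixed $d$-dimensional subspace of $B$, and to users whose requests do not depend on earlier answers. We bound the Haar average of $p(U)$.

**Step 1: Polynomials.** Purify the storage phase. The memory is then a unit vector $\phi(U)$ whose coordinates are homogeneous polynomials of degree $N$ in $U$. By exactness, the no-outage branch has a dilation $L$, which is a contraction satisfying
$$L(\phi(U)\otimes\xi)=U^{\otimes k}\xi\otimes j(U),\qquad\|j(U)\|^2=p(U).\tag{10}$$

Let $c$ be a coordinate of $j$. By (10), $U_{11}^kc$ and $U_{12}^kc$ agree on $\mathrm U(d)$ with homogeneous polynomials $g_1$ and $g_2$ of degree $N$. The identity $U_{12}^kg_1=U_{11}^kg_2$ holds on $\mathrm U(d)$, and hence for all matrices. So $U_{11}^k$ divides $g_1$. Therefore $j$ is a homogeneous polynomial of degree $N-k$, and $j=0$ if $k>N$.

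**Step 2: Fourier coefficients.** For $\lambda\vdash N$ and $\alpha\vdash N-k$, define
$$\hat\phi_\lambda=\int\phi(U)\otimes U_\lambda^\dagger\,dU,\qquad\hat j_\alpha=\int j(U)\otimes U_\alpha^\dagger\,dU .$$
Put $a_\lambda=\|\hat\phi_\lambda\|_2^2/d_\lambda$ and $b_\alpha=\|\hat j_\alpha\|_2^2/d_\alpha$. Plancherel's theorem gives
$$\sum_\lambda d_\lambda^2a_\lambda=1,\qquad\sum_\alpha d_\alpha^2b_\alpha=\int p(U)\,dU.\tag{11}$$

Suppose $\lambda\supseteq\alpha$. There is an isometric intertwiner $\iota:Q_\lambda\to Q_\alpha\otimes A^{\otimes k}$. It satisfies
$$(1\otimes U^{\otimes k})\,\iota\,U_\lambda^\dagger=(U_\alpha^\dagger\otimes1)\,\iota .$$
By (10), applying $L$ to the memory and to $A^{\otimes k}$ maps $(1\otimes\iota)\hat\phi_\lambda$ to $(\hat j_\alpha\otimes1)\iota$.

The first operator has squared Hilbert–Schmidt norm $d_\lambda a_\lambda$. Schur's lemma gives $\mathrm{Tr}_{A^{\otimes k}}\iota\iota^\dagger=(d_\lambda/d_\alpha)1$, so the second has squared norm $d_\lambda b_\alpha$. Since $L$ is a contraction,
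$$a_\lambda\ge b_\alpha\quad\text{whenever }\lambda\supseteq\alpha.\tag{12}$$

**Step 3: Growth.** For a set $\mathcal A$ of partitions of $n-1$, let $w(\mathcal A)=\sum_{\alpha\in\mathcal A}d_\alpha^2$. Let $\mathcal A^+$ be the set of partitions obtained by adding one box to a member of $\mathcal A$. Pieri's rule gives
$$\sum_{\alpha\in\mathcal A}\Pi_\alpha\otimes1\le\sum_{\lambda\in\mathcal A^+}\Pi_\lambda .$$
Take the trace against $\omega_n$, and use $\mathrm{Tr}_{A_n}\omega_n=(D_n/D_{n-1})\,\omega_{n-1}$, which is the partial trace formula for the symmetric projector. The result is
$$w(\mathcal A)/D_{n-1}\le w(\mathcal A^+)/D_n.\tag{13}$$

Apply (13) $k$ times, starting from $\{\alpha:b_\alpha>t\}$. By (12),
$$w(\{\alpha:b_\alpha>t\})\le P(N,k)\,w(\{\lambda:a_\lambda>t\}).$$
Integrating over $t>0$ and using (11) gives $\int p(U)\,dU\le P(N,k)$.

Finally, $P(N,\lfloor rN\rfloor)\to(1-r)^{d^2-1}$ for $0<r<1$, which proves (4). ∎

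## Appendix C: Proof of Theorem 2

Let $M=N+dk$. Let $\Theta$ and $\Theta'$ be the sums of the projectors $\Pi_\lambda$ with $\lambda_d\ge k$, on $A^{\otimes M}$ and $A^{\otimes(M-k)}$ respectively. Deleting $k$ full columns from $\lambda$ does not change $d_\lambda$. Hence
$$\mathrm{Tr}\,\Theta\omega_M=D_N,\qquad\mathrm{Tr}\,\Theta'\omega_{M-k}=D_{N-k}.\tag{14}$$
Pieri's rule gives $1\otimes\Theta'\le\Theta$.

Write $\mathrm{Sym}$ for the average over permutations of the $M$ pairs $A_iB_i$. These permutations commute with $\Theta$ and $\omega_M$. For $0\le j\le k$ and an operator $Y$ on $(AB)^{\otimes j}$, define the completely positive map
$$\Lambda_j(Y)=\Theta\,\omega_M^{-1/2}\;\mathrm{Sym}[Y\otimes\omega_{M-j}]\;\omega_M^{-1/2}\,\Theta .$$
Identities on the remaining $B$ systems are understood.

**Lemma 2.** *Let $W=\mathcal T^\dagger(1_O)$ for a general strategy $\mathcal T$. Then $(\Lambda_k\otimes\mathrm{id}_I)(W)=\Theta\otimes1_I$.*

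*Proof.* By (5),
$$\frac1n\sum_i|1\rangle\rangle\langle\langle1|_{A_iA_0}\otimes\omega_{n-1}=\omega_n^{1/2}X_n\omega_n^{1/2}.$$
Multiply by $Z^T$ on $A_0$ and trace out $A_0$. By Lemma 1, for every matrix $Z$,
$$\frac1n\sum_{i=1}^nZ_{A_i}\otimes\omega_{n-1}=(\mathrm{Tr}Z)\,\omega_n+E_Z,\tag{15}$$
where $E_Z$ is supported on the blocks $\alpha\vdash n$ with $\alpha_d=0$.

Take $n=M-j+1$ with $1\le j\le k$. Adding $j-1$ boxes to such an $\alpha$ leaves fewer than $k$ boxes in row $d$. So $\Theta(1\otimes\Pi_\alpha)=0$. Averaging first over the last $n$ pairs and using (15), we obtain
$$\Lambda_j(Y\otimes Z\otimes1_B)=(\mathrm{Tr}Z)\,\Lambda_{j-1}(Y),\qquad\Lambda_0(1)=\Theta,\tag{16}$$
for every $Y$ on $(AB)^{\otimes(j-1)}$.

Fix a state $\gamma$ on $(AB)^{\otimes M}$, and set $Q=\Lambda_k^\dagger(\gamma)$. This operator is invariant under permutations of its $k$ slots. By (16), $\mathrm{Tr}_{B_k}Q$ acts as the identity on $A_k$, and $\mathrm{Tr}\,Q=d^k\,\mathrm{Tr}\,\Theta\gamma$. Therefore $Q$ is a symmetric tensor in $\mathcal L^{\otimes k}$, where
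$$\mathcal L=\{X:\mathrm{Tr}_BX\in\mathbb C\,1_A\}.$$

The positive multiples of Choi operators contain an open subset of the Hermitian part of $\mathcal L$. By polarization, their $k$th tensor powers span the symmetric tensors. This is the symmetric form of the known expansion of no-signalling channels in product channels [3]. Thus
$$Q=\sum_sc_sJ_s^{\otimes k},\qquad\sum_sc_s=\mathrm{Tr}\,\Theta\gamma,$$
for some Choi operators $J_s$. The second identity follows by taking traces.

Definition 2 says that $\mathrm{Tr}_{(AB)^k}[WJ_s^{\otimes k}]=1_I$. Consequently,
$$\mathrm{Tr}_{(AB)^M}\big[(\Lambda_k\otimes\mathrm{id})(W)\,\gamma\big]=\mathrm{Tr}_{(AB)^k}[WQ]=(\mathrm{Tr}\,\Theta\gamma)\,1_I .$$
Since $\gamma$ is arbitrary, the lemma follows. ∎

We now describe the simulation. Prepare $D_N^{-1/2}(\Theta\omega_M)^{1/2}|1\rangle\rangle^{\otimes M}$, which is a unit vector by (14), and make $M$ parallel calls. The stored state is
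$$\rho=D_N^{-1}(\Theta\omega_M)^{1/2}J^{\otimes M}(\Theta\omega_M)^{1/2}.$$
Put $\omega'=\Theta'\omega_{M-k}$ and $G=(1\otimes\omega'^{1/2})\,\omega_M^{-1/2}$. Note that $G=G\Theta$. The success branch is the following completely positive map:

1. Permute the $M$ pairs uniformly at random.
2. Conjugate by $G$.
3. Apply $\mathcal T$ to the first $k$ pairs and $I$, and discard the other pairs.

The effect operator of this map is
$$\Theta\,\omega_M^{-1/2}\,\mathrm{Sym}[W\otimes\omega']\,\omega_M^{-1/2}\,\Theta\ \le\ (\Lambda_k\otimes\mathrm{id})(W)\ \le\ 1 .$$
Here we used $W\ge0$, $\omega'\le\omega_{M-k}$ and Lemma 2. So the map does not increase the trace, and adding an outage outcome makes it a physical instrument.

The state $\rho$ is permutation invariant, and $G(\Theta\omega_M)^{1/2}=1\otimes\omega'^{1/2}$. After the second step it has therefore become
$$D_N^{-1}\,J^{\otimes k}\otimes\omega'^{1/2}J^{\otimes(M-k)}\omega'^{1/2}.$$
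Since $\mathrm{Tr}_BJ=1_A$, the last factor has trace $\mathrm{Tr}\,\omega'=D_{N-k}$. On input $\xi$, the output is $P(N,k)\,\mathcal T(J^{\otimes k}\otimes\xi)$. ∎

## Appendix D: Proof of the Separation in Theorem 3

The problem is a quantum form of pointer chasing. The lower bound uses a standard reduction to covariant inputs [20] and a Fourier second-moment estimate in the manner of [21].

Let $s\ge1$, $m=2s+2$ and $q=\lceil2\ln m\rceil+9$. In this appendix, representations are those of $\mathrm U(m)$. An instance consists of unitaries $U_1,\dots,U_q$ on $\mathbb C^m$ and unit vectors $u,v\in\mathbb C^m$.

The channel takes a label $\ell\in\{0,\dots,q+1\}$ and an $m$-dimensional register. It measures the label. For $1\le\ell\le q$, it applies $U_\ell$ to the register. For $\ell=0$ it outputs $u$, and for $\ell=q+1$ it outputs $v$. The task is to decide whether
$$|\langle v|U_q\cdots U_1|u\rangle|^2=1\qquad\text{or}\qquad|\langle v|U_q\cdots U_1|u\rangle|^2\le\tfrac12 .$$

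With $q+2$ adaptive calls, one can run a swap test between $v$ and $U_q\cdots U_1u$. It accepts with probability $1$ in the first case and at most $3/4$ in the second. Four repetitions suffice, so $Q_{\rm ad}\le4(q+2)$.

We show that no parallel strategy with $N\le s^2/4$ calls succeeds. Consider two ensembles. In both, $u$ and the $U_\ell$ are independent and Haar distributed. In ensemble 1, $v=U_q\cdots U_1u$. In ensemble 0, $v$ is independent and uniform, and the second case of the promise holds with probability $1-2^{1-m}\ge7/8$. A successful strategy must therefore distinguish the ensembles with bias at least $\frac13-\frac18=\frac5{24}$.

**Step 1: Covariant inputs.** Allow the strategy $N$ simultaneous calls to *each* $U_\ell$, and reveal the lines spanned by $u$ and $v$ after the calls. This can only help, since the strategy may measure its own labels.

The best bias depends only on the marginal $\zeta$ of the input on the called systems. It is concave in $\zeta$, because a flagged mixture can be produced from a purification of the average. It is invariant under permuting the calls to each $U_\ell$.

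It is also invariant under conjugating $\zeta$ by $\bigotimes_\ell V_\ell^{\otimes N}$ for unitaries $V_\ell$. Indeed, with $V_{q+1}=1$, the substitution
$$U_\ell\mapsto V_{\ell+1}^\dagger U_\ell V_\ell,\qquad u\mapsto V_1^\dagger u$$
preserves both ensembles, and the left factors can be applied after the calls.

We may therefore average $\zeta$ over these symmetries. It then becomes scalar on each block $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^q)$ with $\lambda^\ell\vdash N$. Up to a fixed isometry, the output is
$$|\phi(U)\rangle=\bigoplus_{\boldsymbol\lambda}\sqrt{p_{\boldsymbol\lambda}/d_{\boldsymbol\lambda}}\;|U_{\boldsymbol\lambda}\rangle\rangle .$$
Here $p$ is a probability distribution, and $U_{\boldsymbol\lambda}=\bigotimes_\ell(U_\ell)_{\lambda^\ell}$ has dimension $d_{\boldsymbol\lambda}$ and character $\chi_{\boldsymbol\lambda}$.

**Step 2: Second moment.** Fix the lines of $u$ and $v$, and let $\rho_0,\rho_1$ be the conditional average outputs in the two ensembles. Schur orthogonality gives $\rho_0=\bigoplus p_{\boldsymbol\lambda}1/d_{\boldsymbol\lambda}^2$. Hence
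$$\langle\phi(U')|\rho_0^{-1/2}|\phi(U)\rangle=\Phi(U'^{-1}U),\qquad\Phi=\sum_{\boldsymbol\lambda}\sqrt{p_{\boldsymbol\lambda}}\,\chi_{\boldsymbol\lambda}.$$
Hölder's inequality now gives
$$\|\rho_1-\rho_0\|_1^2\le\big\|\rho_0^{-1/4}(\rho_1-\rho_0)\rho_0^{-1/4}\big\|_2^2=\mathbb E\,|\Phi(U'^{-1}U)|^2-1,\tag{17}$$
where $U$ and $U'$ are independent samples from ensemble 1, conditioned on the two lines.

The $L^2$ space of the projective space of $\mathbb C^m$ decomposes into the self-dual representations $\pi_t$, $t\ge0$, with highest weight $(t,0,\dots,0,-t)$. If $h_t$ is the character of the $t$th symmetric power, with $h_{-1}=0$, the character and dimension of $\pi_t$ are
$$\chi_t=|h_t|^2-|h_{t-1}|^2,\qquad e_t=\binom{m+t-1}{t}^2-\binom{m+t-2}{t-1}^2 .$$

Let $u_t$ and $v_t$ be the unit spherical vectors in $\pi_t$ associated with the two lines. Expand conditional expectations in harmonics of $v$. For almost every $v$, this shows that the conditioned law integrates polynomials against the density $\sum_tF_t$, where
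$$F_t(U)=e_t\,\langle v_t|\pi_t(U_q\cdots U_1)|u_t\rangle .$$
The function $F_t$ has squared $L^2$ norm $e_t$. It is a matrix coefficient of the irreducible representation $(\pi_t,\dots,\pi_t)$ of $\mathrm U(m)^q$, whose dimension is $e_t^q$.

For an irreducible representation $\boldsymbol\mu$ of $\mathrm U(m)^q$, we have $\mathbb E\,\chi_{\boldsymbol\mu}(U'^{-1}U)=\|\mathbb E\,U_{\boldsymbol\mu}\|_2^2$. By Plancherel's theorem, this equals $e_t^{1-q}$ if $\boldsymbol\mu=(\pi_t,\dots,\pi_t)$, and is zero for all other $\boldsymbol\mu$.

Let $T_t$ be multiplication by $\chi_t$, compressed to the span of the characters $\chi_\lambda$ with $\lambda\vdash N$. The function $\Phi$ is a unit vector in the $q$th tensor power of this span. Expanding $|\Phi|^2$ in characters, we find from (17) that
$$\|\rho_1-\rho_0\|_1^2\le\sum_{t\ge1}e_t^{1-q}\,\langle\Phi,T_t^{\otimes q}\Phi\rangle\le\sum_{t\ge1}e_t\Big(\frac{\|T_t\|}{e_t}\Big)^q.\tag{18}$$

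**Step 3: Counting strips.** For $t>N$ we have $T_t=0$, since no weight of $Q_\lambda\otimes Q_{\lambda'}^*$ has an entry above $N$. Let $t\le N$.

By Pieri's rule, multiplication by $h_t$ is a $0/1$ matrix in the character basis, which adds a horizontal strip of $t$ boxes. A partition of size at most $2N$ has fewer than $2\sqrt N\le s$ distinct parts. A horizontal strip can therefore be added in, or removed from, at most $s+1$ of its rows.

All row and column sums of the matrix are thus at most $\binom{t+s}{t}$, and so is its operator norm. The same bound holds for $h_{t-1}$. Since $T_t$ is a difference of two positive operators,
$$\|T_t\|\le\binom{t+s}{t}^2 .$$

Put $w_t=(1+t/2s)^{2s}$, so that $w_t\ge1+t$. We use
$$\binom{t+2s}{t}^2\le e_t\le\binom{t+2s+1}{t}^2,\qquad\binom{t+a}{t}=\prod_{i=1}^a\Big(1+\frac ti\Big).$$
The lower bound on $e_t$ gives
$$\frac{\|T_t\|}{e_t}\le\prod_{i=s+1}^{2s}\Big(1+\frac ti\Big)^{-2}\le\frac1{w_t}.$$
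Bernoulli's inequality gives $1+t/i\le w_t^{1/i}$ for $i\le2s$. Also $(1+t/(2s+1))^2\le w_t$. The upper bound on $e_t$ then gives $e_t\le w_t^{2\ln m+3}$. By (18) and the choice of $q$,
$$\|\rho_1-\rho_0\|_1^2\le\sum_{t\ge1}(1+t)^{-6}<\frac1{50}.$$
The bias is therefore below $0.08<5/24$. Hence $Q_{\rm par}>s^2/4$.

Given a large $d$, choose the largest $s$ with $(q+2)m\le d$. Extend the channel by measuring whether the input lies in the unused subspace, and returning a fixed state if it does. This changes neither bound. Since $s=\Omega(d/\log d)$ and $q=O(\log d)$, (7) follows. ∎

## References

[1] O. Gungor, J. Tan, C. E. Koksal, H. El-Gamal, and N. B. Shroff, "Secrecy outage capacity of fading channels," arXiv:1112.2791, 2011.

[2] O. Oreshkov, F. Costa, and Č. Brukner, "Quantum correlations with no causal order," *Nat. Commun.* 3, 1092, 2012.

[3] G. Chiribella, G. M. D'Ariano, P. Perinotti, and B. Valiron, "Quantum computations without definite causal structure," *Phys. Rev. A* 88, 022318, 2013.

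[4] A. W. Harrow, A. Hassidim, D. W. Leung, and J. Watrous, "Adaptive versus nonadaptive strategies for quantum channel discrimination," *Phys. Rev. A* 81, 032339, 2010.

[5] J. Bavaresco, M. Murao, and M. T. Quintino, "Strict hierarchy between parallel, sequential, and indefinite-causal-order strategies for channel discrimination," *Phys. Rev. Lett.* 127, 200504, 2021.

[6] K. Fang, O. Fawzi, R. Renner, and D. Sutter, "Chain rule for the quantum relative entropy," *Phys. Rev. Lett.* 124, 100501, 2020.

[7] B. Bergh, N. Datta, R. Salzmann, and M. M. Wilde, "Parallelization of adaptive quantum channel discrimination in the non-asymptotic regime," *IEEE Trans. Inf. Theory* 70, 2024.

[8] S. Kurdziałek, W. Górecki, F. Albarelli, and R. Demkowicz-Dobrzański, "Using adaptiveness and causal superpositions against noise in quantum metrology," *Phys. Rev. Lett.* 131, 090801, 2023.

[9] Y. Yang, R. Renner, and G. Chiribella, "Optimal universal programming of unitary gates," *Phys. Rev. Lett.* 125, 210501, 2020.

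[10] S. Ishizaka and T. Hiroshima, "Asymptotic teleportation scheme as a universal programmable quantum processor," *Phys. Rev. Lett.* 101, 240501, 2008.

[11] S. Pirandola, R. Laurenza, C. Lupo, and J. L. Pereira, "Fundamental limits to quantum channel discrimination," *npj Quantum Inf.* 5, 50, 2019.

[12] M. Studziński, S. Strelchuk, M. Mozrzymas, and M. Horodecki, "Port-based teleportation in arbitrary dimension," *Sci. Rep.* 7, 10871, 2017.

[13] M. Christandl, F. Leditzky, C. Majenz, G. Smith, F. Speelman, and M. Walter, "Asymptotic performance of port-based teleportation," *Commun. Math. Phys.* 381, 2021.

[14] S. Strelchuk, M. Horodecki, and J. Oppenheim, "Generalized teleportation and entanglement recycling," *Phys. Rev. Lett.* 110, 010505, 2013.

[15] P. Kopszak, D. Grinko, A. Burchardt, M. Ozols, M. Studziński, and M. Mozrzymas, "Entanglement recycling in two-step port-based teleportation," arXiv:2504.00710, 2025.

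[16] M. Sedlák, A. Bisio, and M. Ziman, "Optimal probabilistic storage and retrieval of unitary channels," *Phys. Rev. Lett.* 122, 170502, 2019.

[17] M. Mozrzymas, M. Studziński, and P. Kopszak, "Optimal multi-port-based teleportation schemes," *Quantum* 5, 477, 2021.

[18] W. Fulton and J. Harris, *Representation Theory: A First Course*. Springer, 1991.

[19] C. Zalka, "Grover's quantum searching algorithm is optimal," *Phys. Rev. A* 60, 2746, 1999.

[20] A. Bisio, G. Chiribella, G. M. D'Ariano, S. Facchini, and P. Perinotti, "Optimal quantum learning of a unitary transformation," *Phys. Rev. A* 81, 032324, 2010.

[21] P. Diaconis and M. Shahshahani, "Generating a random permutation with random transpositions," *Z. Wahrsch. Verw. Gebiete* 57, 1981.
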